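# On Positive Formulas for Quiver Coefficients

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper gives a positive counting rule for the cohomological quiver coefficients of every Dynkin quiver, in every orientation.

Let $Q$ be a quiver without oriented cycles. Number its vertices $1,\dots,n$ so that each arrow $a:t(a)\to h(a)$ has $t(a)<h(a)$. Fix spaces $E_i=\mathbb C^{e_i}$. The group $G=\prod_i GL(E_i)$ acts on
$$R=\bigoplus_a \operatorname{Hom}(E_{t(a)},E_{h(a)}).$$
The equivariant class of an orbit closure $\Omega\subset R$ is the universal formula for the corresponding degeneracy locus of a diagram of vector bundle maps. Put $M_i=\bigoplus_{h(a)=i}E_{t(a)}$. Following A. Buch [B2], write
$$[\Omega]=\sum_{\mu}c_\mu(\Omega)\,\prod_{i=1}^n s_{\mu_i}(E_i-M_i),\tag{0.1}$$
where $\mu_i$ is a partition with at most $e_i$ parts. The integers $c_\mu(\Omega)$ are the cohomological *quiver coefficients*.

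For a single arrow, (0.1) is the Thom–Porteous formula. For the equioriented quiver of type $A$, the coefficients were introduced by Buch and W. Fulton [BF]. In that case A. Knutson, E. Miller and M. Shimozono [KMS] found positive rules for them, and Buch, F. Sottile and A. Yong [BSY] identified them with Schubert structure constants.

For other Dynkin quivers, $[\Omega]$ can be computed by interpolation [FR], by divided differences [KS], by an algorithm of Buch [B2], or by iterated residues [Ri], [A]. None of these is a positive rule for (0.1). There are also formulas for all orientations in type $A$ ([BR], [KKR]), but they expand $[\Omega]$ in other polynomials. Buch conjectured that the $c_\mu(\Omega)$ are nonnegative, and gave positive rules in type $A_3$. We know of no positive rule in the literature for types $D$ and $E$, or for arbitrary orientations in type $A$.

Our formula requires some notation. Let $Q$ be Dynkin and $\Omega=\overline{G\cdot X}$. Order the isotypic components of $X=X_1\oplus\dots\oplus X_r$ so that
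$$\operatorname{Ext}^1(X_k,X_l)=0\quad(k\le l),\qquad \operatorname{Hom}(X_l,X_k)=0\quad(k<l).\tag{0.2}$$
Divide $[e_i]=\{1,\dots,e_i\}$ into consecutive blocks of sizes $\dim X_1(i),\dots,\dim X_r(i)$. For $p$ in the $k$-th block of $[e_{h(a)}]$, set
$$f_a(p)=\dim X_1(t(a))+\dots+\dim X_k(t(a)).$$
Let $N=\dim R+\sum_i e_i$, and let $w_\circ$ be the longest element of $S_N$.

For each arrow $a$, let $z_a$ be the permutation with code $(N-f_a(1),\dots,N-f_a(e_{h(a)}))$, and put
$$\mathcal C(f_a,N)=\{(u,v)\ :\ v\in S_N,\ \ u=w_\circ vw_\circ z_a,\ \ \ell(u)+\ell(v)=\ell(z_a)\}.\tag{0.3}$$

For each vertex $i$, let $\tau_i\in S_{e_i}$ be the longest permutation that increases on every block. Let $g_i$ be the Grassmannian permutation, with no descent outside position $e_i$, of shape
$$\lambda_i=\mu_i+(m_i^{\,e_i}),\qquad m_i=\sum_{h(a)=i}(N-e_{t(a)}).$$
Put
$$w_i=g_i\tau_i.\tag{0.4}$$
Finally, $\langle w\mid u_1,\dots,u_k\rangle$ denotes the coefficient of the Schubert polynomial $\mathfrak S_w$ in $\mathfrak S_{u_1}\cdots\mathfrak S_{u_k}$. It is a nonnegative integer.

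**State sum formula.** *For every orbit closure $\Omega$ of a Dynkin quiver and every $\mu$,*
$$c_\mu(\Omega)=\sum\ \prod_{i=1}^n\big\langle\, w_i\ \big|\ (u_a)_{h(a)=i},\ (v_a)_{t(a)=i}\,\big\rangle ,$$
*where the sum is over all choices of a pair $(u_a,v_a)\in\mathcal C(f_a,N)$ for each arrow.*

As in [P], we take a *counting rule* to mean membership in the class #P: the number must count strings of polynomial length that pass a polynomial-time test. R. Hodges and H. Yin [HY] recently proved that type $A$ Schubert structure constants have such a rule. All the permutations in the state sum have polynomial size, and we obtain our main result.

**Counting rule.** *The function $(Q,\Omega,\mu)\mapsto c_\mu(\Omega)$, where $Q$ ranges over all Dynkin quivers and the numerical data are given in unary, belongs to #P.*

The same holds for all orbit closures of matrix pencils, and for the orbit closure of any representation of an acyclic quiver that is given with a decomposition (0.2). We also obtain a rule for the number of flags of subrepresentations of a general representation of any quiver.

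The state sum formula is independent of [HY], while the counting rule depends on it. The objects counted are built from the witnesses of [HY], so this is not a tableau rule. We do not treat the K-theoretic coefficients of [B2].

Here is an outline of the argument. M. Reineke's desingularization [Re] expresses $[\Omega]$ as a divided difference of a product of linear factors $x-y$, with one group of factors for each arrow. Extracting a coefficient of (0.1) multiplies each group by a geometric series, as in the residue calculus of [Ri] and [A]. The main observation is that this series removes all the signs. After multiplication by a power of the determinant, each arrow contributes a sum of products $\mathfrak S_u(x)\mathfrak S_v(y)$ with coefficients $1$, up to a certain degree in $y$. Acyclicity shows that higher degrees do not contribute.

Sections 1 and 2 collect the background and compute $[\Omega]$. Section 3 states the formulas and derives the counting rule from them. Section 4 establishes two identities, from which the formulas are deduced in Section 5.

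## 1. Schur and Schubert Polynomials

### 1.1 Buch's basis

Let $x^i=(x^i_1,\dots,x^i_{e_i})$ be the Chern roots of $E_i$. Then $H_G^*(R)$ is the ring of integer polynomials that are symmetric in each alphabet $x^i$. For alphabets $x=(x_1,\dots,x_e)$ and $y$, and a partition $\nu$ with at most $e$ parts, set
$$\sum_k h_k(x/y)\,T^k=\frac{\prod_q(1-y_qT)}{\prod_p(1-x_pT)},\qquad s_\nu(x/y)=\det\big(h_{\nu_j-j+l}(x/y)\big)_{1\le j,l\le e}.$$
By definition, $s_\nu(E_i-M_i)=s_\nu(x^i/y^i)$, where $y^i$ is the list of Chern roots of $M_i$.

The polynomial $s_\nu(x^i/y^i)$ is $s_\nu(x^i)$ plus terms of lower degree in $x^i$, and $y^i$ involves only alphabets $x^j$ with $j<i$. Hence the products in (0.1) form a $\mathbb Z$-basis of $H^*_G(R)$. We write $c_\mu(\Phi)$ for the coefficients of any class $\Phi$ in this basis.

### 1.2 Schubert polynomials

Let $\partial_q=(1-s_q)/(x_q-x_{q+1})$, and let $\partial_v=\partial_{q_1}\cdots\partial_{q_l}$ for a reduced word $v=s_{q_1}\cdots s_{q_l}$. In $\mathbb Z[x_1,\dots,x_N]$, let $I_N$ be the ideal generated by the homogeneous symmetric polynomials of positive degree. Let $\mathcal H_N$ be the span of the monomials $x^\alpha$ with $\alpha_q\le N-q$ for all $q$. The following facts are due to Lascoux and Schützenberger; see [M1].

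**Theorem 1.1.**

*(i) $\mathfrak S_w$ is homogeneous of degree $\ell(w)$ and has nonnegative coefficients. The $\mathfrak S_w$ form a basis of $\mathbb Z[x_1,x_2,\dots]$. Those with $w\in S_N$ form a basis of $\mathcal H_N$, and $\mathbb Z[x_1,\dots,x_N]=\mathcal H_N\oplus I_N$.*

*(ii) $\partial_v\mathfrak S_w=\mathfrak S_{wv^{-1}}$ if $\ell(wv^{-1})=\ell(w)-\ell(v)$, and $\partial_v\mathfrak S_w=0$ otherwise.*

*(iii) If $g$ has no descent outside position $e$, and $g(p)=p+\lambda_{e+1-p}$ for $p\le e$, then $\mathfrak S_g=s_\lambda(x_1,\dots,x_e)$.*

*(iv) (Cauchy identity) If the code of $z$ is a partition $\kappa$, then*
$$\prod_p\prod_{q\le\kappa_p}(x_p-t_q)=\sum_{b\,:\ \ell(bz)=\ell(z)-\ell(b)}\mathfrak S_{bz}(x)\,\mathfrak S_b(-t).\qquad\square$$

By (ii), the coefficient of $\mathfrak S_v$ in a polynomial $H$ is $(\partial_vH)(0)$. For $v\in S_N$ the operator $\partial_v$ preserves $I_N$. Therefore every $H\in\mathbb Z[x_1,\dots,x_N]$ satisfies
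$$H\equiv\sum_{v\in S_N}(\partial_vH)(0)\,\mathfrak S_v\pmod{I_N}.\tag{1.1}$$

### 1.3 Structure constants

The Schubert structure constant $c_{u,v}^w=\langle w\mid u,v\rangle$ is nonnegative, and vanishes unless $u,v\le w$ in Bruhat order. So for $w\in S_L$,
$$\langle w\mid u_1,\dots,u_k\rangle=\sum_{\mathrm{id}=\pi_0,\ \pi_1,\dots,\ \pi_k=w}\ \prod_{j=1}^k c_{\pi_{j-1},\,u_j}^{\,\pi_j},\tag{1.2}$$
with all $\pi_j$ in $S_L$.

**Theorem 1.2** (Hodges–Yin [HY, Theorem 1.1]). *The function $(u,v,w)\mapsto c_{u,v}^w$, for permutations given in one-line notation, belongs to #P.* $\square$

## 2. Classes of Orbit Closures

The construction in this section is Reineke's [Re], and its use for computing classes goes back to [KS] and [B2]. We give the short proofs in a form that also covers pencils.

### 2.1 Staircases

**Definition 2.1.** A *staircase* $\mathbf f$ consists of:

- a division of each $[e_i]$ into consecutive intervals, called blocks;
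- for each arrow, a weakly increasing function $f_a:[e_{h(a)}]\to\{0,\dots,e_{t(a)}\}$ that is constant on blocks, and whose nonzero values are last elements of blocks of $[e_{t(a)}]$.

Let $P\subset G$ be the block lower triangular subgroup. It preserves the subspace
$$Z_{\mathbf f}=\{\varphi\in R\ :\ (\varphi_a)_{pq}=0\text{ whenever }q>f_a(p)\}.$$
The product of the torus weights of $R/Z_{\mathbf f}$ is $\prod_aF_a$, where
$$F_a=\prod_{p=1}^{e_{h(a)}}\ \prod_{f_a(p)<q\le e_{t(a)}}\big(x^{h(a)}_p-x^{t(a)}_q\big).$$
Each $F_a$ is symmetric in the variables of every block. Put $D_a=\deg F_a$ and $D=\sum_aD_a$, so that $D\le\dim R$.

Define $\tau_i$ from the blocks as in the Introduction, and let $\partial_\tau=\prod_i\partial_{\tau_i}$, with $\partial_{\tau_i}$ acting on $x^i$. Let $W$ and $W_P$ be the Weyl groups of $G$ and $P$. For a block-symmetric polynomial $H$, the standard formula for the longest divided difference gives
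$$\partial_\tau H=\sum_{w\in W/W_P}w\left(\frac{H}{\prod(x^i_p-x^i_q)}\right),\tag{2.1}$$
where the product is over all $i$ and all $p<q$ in different blocks. In particular, $\partial_\tau H$ is symmetric in each alphabet. We set
$$\Phi_{\mathbf f}=\partial_\tau\prod_aF_a\ \in H_G^*(R).$$

### 2.2 Models

A *model* of a representation $X\in R$ is a pair $(P,Z)$, where $P$ is block lower triangular and $Z\subset R$ is a $P$-stable linear subspace, such that $P\cdot X$ is a dense subset of $Z$ and $\operatorname{Aut}X\subset P$. For example, if $\operatorname{Ext}^1(X,X)=0$, then $(G,R)$ is a model of $X$.

**Lemma 2.2.** *Let $(P,Z)$ be a model of $X$, and let $H$ be the product of the torus weights of $R/Z$. Then $[\overline{G\cdot X}]=\partial_\tau H$.*

*Proof.* The map $G\times^PZ\to R$ is proper. Its source has the dense orbit $G/(P\cap\operatorname{Aut}X)=G/\operatorname{Aut}X$, which maps isomorphically onto $G\cdot X$. Thus the map is birational onto $\overline{G\cdot X}$.

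The class of $G\times^PZ$ in $G/P\times R$ is the Euler class of the bundle $G\times^P(R/Z)$. Its push-forward to $R$, computed by localization at the points $wP$, is the right side of (2.1). $\square$

**Lemma 2.3.** *Suppose $X'$ and $X''$ have models $(P',Z')$ and $(P'',Z'')$, and that $\operatorname{Ext}^1(X',X'')=\operatorname{Hom}(X'',X')=0$. Then $X'\oplus X''$ has the model*
$$P=\begin{pmatrix}P'&0\\ *&P''\end{pmatrix},\qquad Z=\begin{pmatrix}Z'&0\\ *&Z''\end{pmatrix}.$$

*Proof.* Since $\operatorname{Hom}(X'',X')=0$, each automorphism of $X'\oplus X''$ is block lower triangular, with diagonal entries in $\operatorname{Aut}X'$ and $\operatorname{Aut}X''$. So it lies in $P$.

The differential of the orbit map $P\to Z$ is a direct sum of three maps. Two of them are the corresponding maps for $X'$ and $X''$, which are onto. The third is the standard map
$$\bigoplus_i\operatorname{Hom}(X'(i),X''(i))\longrightarrow\bigoplus_a\operatorname{Hom}(X'(t(a)),X''(h(a))),$$
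whose cokernel is $\operatorname{Ext}^1(X',X'')=0$. Hence the orbit is dense. $\square$

### 2.3 Dynkin quivers and matrix pencils

An orbit of a Dynkin quiver is specified by the dimension vectors and multiplicities of its indecomposable summands. A matrix pencil is a representation of the quiver with two arrows $a,b:1\to2$. For a pencil we take as input the minimal indices and the Jordan type at each eigenvalue.

**Proposition 2.4.** *Let $X$ be one of the following:*

*(i) a representation of an acyclic quiver, given by the dimension vectors of the summands in a decomposition (0.2);*

*(ii) a representation of a Dynkin quiver;*

*(iii) a matrix pencil.*

*Then $[\overline{G\cdot X}]=\Phi_{\mathbf f}$ for a staircase $\mathbf f$ computable in polynomial time. In cases (i) and (ii), it is the staircase described in the Introduction.*

*Proof.* (i) No $X_k$ has self-extensions. Repeated use of Lemma 2.3 gives the model $(P,Z_{\mathbf f})$, and Lemma 2.2 applies.

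(ii) The indecomposables of a Dynkin quiver admit an ordering that satisfies (0.2); see [Re] or [ARS, Chapter VIII]. It remains to find one efficiently. The existence of this ordering shows that, for each ordered pair of indecomposables, at least one of $\operatorname{Hom}$ and $\operatorname{Ext}^1$ vanishes. The difference of their dimensions is the Euler form
$$\chi(\alpha,\beta)=\sum_i\alpha_i\beta_i-\sum_a\alpha_{t(a)}\beta_{h(a)}.$$
So an ordering satisfies (0.2) exactly when $\alpha$ precedes $\beta\ne\alpha$ whenever $\chi(\alpha,\beta)>0$ or $\chi(\beta,\alpha)<0$. A topological sort finds one.

(iii) List the preprojective isotypic components by increasing dimension, then the regular components (one for each eigenvalue), and then the preinjective isotypic components by decreasing dimension. The conditions (0.2) hold for $k<l$, and the nonregular components have no self-extensions [ARS, VIII.7].

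Up to interchanging $a$ and $b$, a regular component has the form $X_a=1$, $X_b=\zeta+\nu$, with $\zeta\in\mathbb C$ and $\nu$ nilpotent. Let $K$ be the stabilizer of the flag $\ker\nu\subset\ker\nu^2\subset\cdots$. Choose a basis in which $K$ is block lower triangular, and let $\mathfrak n$ be the nilradical of its Lie algebra $\mathfrak k$. Set
$$P=K\times K,\qquad Z=\{\varphi:\ \varphi_a\in\mathfrak k,\ \ \varphi_b-\zeta\varphi_a\in\mathfrak n\}.$$
The automorphism group of the component is the centralizer of $\nu$, embedded diagonally in $P$. Its dimension is the sum of the squares of the block sizes, which is $\dim\mathfrak k-\dim\mathfrak n$. The $P$-orbit therefore has dimension $\dim\mathfrak k+\dim\mathfrak n=\dim Z$, so $(P,Z)$ is a model.

Combine the models of all the components by Lemma 2.3. The torus weights of the resulting quotient $R/Z$ do not depend on the scalars $\zeta$. When these are all set to $0$, the subspace $Z$ is $Z_{\mathbf f}$ for a staircase that is read off from the block sizes. Lemma 2.2 finishes the proof. $\square$

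## 3. Positive Formulas

### 3.1 The state sum formula

**Theorem 3.1.** *Let $\mathbf f$ be a staircase on an acyclic quiver, and let $N\ge D+\max_ie_i$. Define $\mathcal C(f_a,N)$ and $w_i$ by (0.3) and (0.4). Then, for every $\mu$,*
$$c_\mu(\Phi_{\mathbf f})=\sum_{(u_a,v_a)\in\mathcal C(f_a,N)}\ \prod_{i=1}^n\big\langle\, w_i\ \big|\ (u_a)_{h(a)=i},\ (v_a)_{t(a)=i}\,\big\rangle.\tag{3.1}$$

The proof is in Section 5. Together with Proposition 2.4, the theorem gives the state sum formula of the Introduction.

**Example 3.2.** Take the quiver of type $D_4$ with arrows $1\to2$, $1\to3$, $1\to4$, and $e=(2,1,1,1)$. Let $\Omega$ consist of the triples of linear forms on $\mathbb C^2$ that vanish on a common line. Here $X_1$ and $X_2$ have dimension vectors $(1,1,1,1)$ and $(1,0,0,0)$. Thus $f_a(1)=1$ for each arrow, and $\tau_1=s_1$.

Write $y=x^1$. The pairs in $\mathcal C(f_a,N)$ have $\mathfrak S_u=x^{N-1-j}$ and $\mathfrak S_v=y_1^j$, for $0\le j<N$. The factor of (3.1) at a leaf $i$ forces $j=1-|\mu_i|$. If $J$ is the sum of the three values of $j$, the factor at the center is the coefficient of $s_{\mu_1}(y)$ in $\partial_1y_1^J=h_{J-1}(y)$. With $\xi_i=s_{(1)}(E_i-E_1)$, we get
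$$[\Omega]=s_{(2)}(y)+s_{(1)}(y)(\xi_2+\xi_3+\xi_4)+\xi_2\xi_3+\xi_2\xi_4+\xi_3\xi_4.$$
This agrees with the Thom–Porteous formula for the map $E_1\to E_2\oplus E_3\oplus E_4$. $\square$

### 3.2 The counting rule

**Theorem 3.3.** *With numerical data in unary, the function $(Q,\mathbf f,\mu)\mapsto c_\mu(\Phi_{\mathbf f})$, where $Q$ ranges over all acyclic quivers, belongs to #P. The same holds for the quiver coefficients of each of the three families of orbit closures in Proposition 2.4.*

*Proof.* If $\sum_i|\mu_i|>D$, the coefficient is zero and we accept nothing. Otherwise take $N=\dim R+\sum_ie_i$ and $L=(A+2)N$, where $A$ is the number of arrows. We have $z_a\in S_{N+e_{h(a)}}$, and
$$e_i+|\mu_i|+m_i\le N+AN.$$
Hence all permutations in (3.1) lie in $S_L$, and $L$ is polynomial in the input size. The permutations $z_a$ and $w_i$ are computable in polynomial time.

Fix an order on the arrows at each vertex. A witness consists of:

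1. a pair $(u_a,v_a)\in\mathcal C(f_a,N)$ for each arrow;
2. for each vertex $i$, a sequence $\mathrm{id}=\pi_0,\dots,\pi_k=w_i$ in $S_L$, where $k$ is the number of arrows at $i$;
3. a witness from Theorem 1.2 for each structure constant in the corresponding term of (1.2).

These data have polynomial length and can be checked in polynomial time. By (1.2) and Theorem 3.1, the number of witnesses is exactly $c_\mu(\Phi_{\mathbf f})$. The last assertion follows from Proposition 2.4. $\square$

**Remark 3.4.** Skew Schur functions are Stanley symmetric functions [BJS], and the Schur coefficients of the latter are quiver coefficients of type $A$ [B1]. Both constructions take polynomial time. Computing Littlewood–Richardson coefficients from unary input is #P-hard under Turing reductions, by theorems of Liu–Meng and of Panova (see [HY, §1.1]). Computing Dynkin quiver coefficients is therefore #P-complete under such reductions. $\square$

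### 3.3 General representations

In this subsection $Q$ may have loops and oriented cycles. For a staircase $\mathbf f$ and $\varphi\in R$, let
$$Y_\varphi=\{gP\in G/P\ :\ g^{-1}\varphi\in Z_{\mathbf f}\}.$$
Suppose the staircase is built, as in the Introduction, from a sequence of dimension vectors. Then $Y_\varphi$ is the variety of flags of subrepresentations of $\varphi$ whose successive quotients have these dimension vectors. The Schubert classes of $G/P$ are the products $\prod_i\mathfrak S_{w_i}(x^i)$, where now $w_i$ is any element of $S_{e_i}$ that increases on blocks.

**Theorem 3.5.** *For general $\varphi$, the coefficient of $\prod_i\mathfrak S_{w_i}(x^i)$ in $[Y_\varphi]$ is the right side of (3.1), with $\mathcal C(f_a,e_{t(a)})$ in place of $\mathcal C(f_a,N)$. This coefficient belongs to #P. When $D=\dim G/P$, the choice $w_i=\tau_i$ gives the number of points of $Y_\varphi$.*

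The proof is in Section 5. Two special cases of the formula were known, by the same combination of an Euler class with a Cauchy identity.

- *A single subrepresentation.* The vertex factors are Littlewood–Richardson coefficients, and we recover the count of [CB] and [DSW].
- *A single loop.* The varieties $Y_\varphi$ include the regular semisimple Hessenberg varieties, whose classes are treated in [AT].

For longer flags, J. Fei [F] expresses such numbers as integral linear combinations of dimensions of spaces of semi-invariants.

## 4. Coefficient Extraction and a Truncated Cauchy Identity

Throughout, $(1-y/x)^{-1}$ means $\sum_{j\ge0}y^jx^{-j}$.

### 4.1 Extracting a coefficient

For $x=(x_1,\dots,x_e)$, let $\Delta(x)=\prod_{p<q}(x_p-x_q)$ and $\delta=(e-1,\dots,1,0)$.

**Lemma 4.1.** *Let $\mu$ and $\nu$ be partitions with at most $e$ parts. The coefficient of $x^{\mu+\delta}$ in*
$$\Delta(x)\,s_\nu(x/y)\prod_{p,q}(1-y_q/x_p)^{-1}$$
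*is $1$ if $\mu=\nu$, and $0$ otherwise.*

*Proof.* Let $H_k(T)$ be the polynomial part of $T^k\prod_q(1-y_q/T)$. We first show that
$$\Delta(x)\,s_\nu(x/y)=\det\big(H_{\nu_j+e-j}(x_p)\big)_{j,p}.\tag{4.1}$$
Write $\prod_q(1-y_qT)=\sum_m\gamma_mT^m$. Then $h_k(x/y)=\sum_m\gamma_mh_{k-m}(x)$ and $H_k(T)=\sum_{m\le k}\gamma_mT^{k-m}$. Expand both sides of (4.1) by multilinearity in the rows. The terms agree by the Jacobi–Trudi identity [M2, I.3],
$$\Delta(x)\det\big(h_{\beta_j-e+l}(x)\big)=\det\big(x_p^{\beta_j}\big)\qquad(\beta\in\mathbb Z_{\ge0}^e),$$
and because the determinant on the left has a zero row if some $\beta_j$ is negative.

Now
$$H_k(T)\prod_q(1-y_q/T)^{-1}=T^k+(\text{negative powers of }T).$$
The monomial $x^{\mu+\delta}$ has no negative exponents. By (4.1), the coefficient we want is therefore its coefficient in $\det(x_p^{\nu_j+e-j})$. $\square$

Let $Q$ be acyclic, and put
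$$\Pi=\prod_a\Pi_a,\qquad \Pi_a=\prod_{p,q}\big(1-x_q^{t(a)}/x_p^{h(a)}\big)^{-1}.$$
Suppose a term of $\Pi_a$ of degree $j_a$ in $x^{t(a)}$ is chosen for each arrow. The degrees of the product in the alphabets $x^1,\dots,x^n$ determine $\sum_aj_a(h(a)-t(a))$, and so they bound every $j_a$. Each multihomogeneous component of $\Pi$ is thus a Laurent polynomial, symmetric in each alphabet. All operations on series below are carried out component by component.

For such a series $H$, let $\Gamma_\mu(H)$ be the coefficient of $\prod_i(x^i)^{\mu_i+\delta}$ in $H\prod_i\Delta(x^i)$. If $H$ is a polynomial that is symmetric in each alphabet, then $\Gamma_\mu(H)$ is the coefficient of $\prod_is_{\mu_i}(x^i)$ in $H$.

**Corollary 4.2.** *For every $\Phi\in H_G^*(R)$, we have $c_\mu(\Phi)=\Gamma_\mu(\Phi\,\Pi)$.*

*Proof.* By linearity, take $\Phi=\prod_is_{\nu_i}(x^i/y^i)$. Then $\Phi\,\Pi\prod_i\Delta(x^i)$ is a product of $n$ series of the kind in Lemma 4.1, and the $i$-th of them involves only $x^1,\dots,x^i$. Apply the lemma to $x^n$, then to $x^{n-1}$, and so on. $\square$

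### 4.2 The contribution of an arrow

Let $f:[e]\to\{0,\dots,e'\}$ be weakly increasing, and let $N\ge e'$. Take alphabets $x=(x_1,\dots,x_e)$ and $y=(y_1,\dots,y_N)$. Here $I_N$ and $\mathcal H_N$ refer to the variables $y$, with coefficients extended to Laurent polynomials in $x$. Put
$$C(x,y)=\sum_{(u,v)\in\mathcal C(f,N)}\mathfrak S_u(x)\,\mathfrak S_v(y).$$

**Lemma 4.3.**

*(i) $\displaystyle\prod_{p=1}^e\ \prod_{f(p)<q\le N}(x_p-y_q)\equiv C(x,y)\pmod{I_N}$.*

*(ii) For each $j\le N-e'$, the components of degree $j$ in $y$ of $C(x,y)$ and of*
$$B(x,y)=(x_1\cdots x_e)^{N-e'}\ \prod_{p=1}^e\ \frac{\prod_{f(p)<q\le e'}(x_p-y_q)}{\prod_{q\le e'}(1-y_q/x_p)}$$
*are equal.*

*Proof.* (i) Use Theorem 1.1 (iv) with $\kappa_p=N-f(p)$. After replacing $t$ by $-t$, all coefficients in that identity are nonnegative. So the polynomials $\mathfrak S_{bz}$ and $\mathfrak S_b$ that occur involve only $x_1,\dots,x_e$ and $t_1,\dots,t_N$, respectively. Substitute $t_q=y_{N+1-q}$. The left side becomes the product in (i).

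Let $\theta$ be the automorphism $y_q\mapsto-y_{N+1-q}$. It satisfies $\partial_q\theta=\theta\,\partial_{N-q}$. For $v\in S_N$, this gives
$$(\partial_v\,\theta\,\mathfrak S_b)(0)=(\partial_{w_\circ vw_\circ}\mathfrak S_b)(0),$$
which is $1$ if $b=w_\circ vw_\circ$ and $0$ otherwise. By (1.1), $\theta\,\mathfrak S_b$ is congruent to $\mathfrak S_{w_\circ bw_\circ}(y)$ if $b\in S_N$, and to $0$ if $b\notin S_N$. This proves (i).

(ii) Cancelling common factors gives
$$B=\prod_px_p^{N-f(p)}\prod_{q\le f(p)}(1-y_q/x_p)^{-1}.$$
We have $\prod_{q\le N}(1-y_q/x_p)\equiv1$ modulo $I_N$. So in each degree in $y$, the series $B$ is congruent to the product in (i), and hence to $C$.

The series $B$ involves only $y_1,\dots,y_{e'}$. A monomial in these variables of degree $j\le N-e'$ lies in $\mathcal H_N$. So does $C$, by Theorem 1.1 (i). Since $\mathcal H_N\cap I_N=0$, the congruence in degree $j$ is an equality. $\square$

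By (ii) and the nonnegativity of coefficients, $\mathfrak S_v$ involves only $y_1,\dots,y_{e'}$ whenever $(u,v)\in\mathcal C(f,N)$ and $\ell(v)\le N-e'$.

## 5. Proofs of the State Sum Formulas

### 5.1 Proof of Theorem 3.1

The following bound shows that Lemma 4.3 (ii) covers all the degrees that contribute.

**Lemma 5.1.** *Suppose the integers $j_a\ge0$ satisfy*
$$\sum_{t(a)=i}j_a+\sum_{h(a)=i}(D_a-j_a)=|\mu_i|+\ell(\tau_i)\qquad(1\le i\le n).\tag{5.1}$$
*Then $j_a\le D$ for every arrow $a$.*

*Proof.* Adding all the equations shows that their right sides, which are nonnegative, sum to $D$. Adding only those with $i\le k$ gives
$$\sum_{h(a)\le k}D_a+\sum_{t(a)\le k<h(a)}j_a\le D.$$
For a given arrow $a$, take $k=t(a)$. $\square$

The series $\Pi$ is symmetric in each alphabet, so it commutes with $\partial_\tau$. Corollary 4.2 gives
$$c_\mu(\Phi_{\mathbf f})=\Gamma_\mu\Big(\partial_\tau\prod_aF_a\Pi_a\Big).$$
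Let
$$B_a=\big(x^{h(a)}_1\cdots x^{h(a)}_{e_{h(a)}}\big)^{N-e_{t(a)}}\,F_a\,\Pi_a .$$
This is the series of Lemma 4.3 (ii) for $f=f_a$ and $e'=e_{t(a)}$. The product of the extra factors over all arrows is $\prod_i(x_1^i\cdots x_{e_i}^i)^{m_i}$. It commutes with $\partial_\tau$ and shifts each $\mu_i$ to $\lambda_i$. Hence
$$c_\mu(\Phi_{\mathbf f})=\Gamma_\lambda\Big(\partial_\tau\prod_aB_a\Big).\tag{5.2}$$

The component of $B_a$ of degree $j_a$ in $x^{t(a)}$ has degree
$$D_a-j_a+e_{h(a)}(N-e_{t(a)})\tag{5.3}$$
in $x^{h(a)}$. A product of such components contributes to (5.2) only if its degree in each $x^i$ is $|\lambda_i|+\ell(\tau_i)$. This condition is exactly (5.1). By Lemma 5.1, we may replace $B_a$ by the sum $B'_a$ of its components with $j_a\le D$. Since $D\le N-e_{t(a)}$, Lemma 4.3 (ii) gives
$$B_a'=\sum_{\substack{(u,v)\in\mathcal C(f_a,N)\\ \ell(v)\le D}}\mathfrak S_u\big(x^{h(a)}\big)\,\mathfrak S_v\big(x^{t(a)}\big).\tag{5.4}$$

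Thus $H=\prod_aB'_a$ is a polynomial. It is block-symmetric, because every component of each $B_a$ is. So $\partial_\tau H$ is symmetric in each alphabet, and (5.2) is its coefficient of
$$\prod_is_{\lambda_i}(x^i)=\prod_i\mathfrak S_{g_i}(x^i).$$
That coefficient is the constant term of $\big(\prod_i\partial_{g_i}\partial_{\tau_i}\big)H$.

The permutation $g_i$ increases on $[e_i]$, and $\tau_i\in S_{e_i}$. Hence $\ell(g_i\tau_i)=\ell(g_i)+\ell(\tau_i)$, and $\partial_{g_i}\partial_{\tau_i}=\partial_{w_i}$. It follows that $c_\mu(\Phi_{\mathbf f})$ is the coefficient of $\prod_i\mathfrak S_{w_i}(x^i)$ in $H$. Substituting (5.4), we obtain (3.1) with the additional restriction $\ell(v_a)\le D$ for all $a$.

It remains to remove this restriction. Take any nonzero term of (3.1), and put $j_a=\ell(v_a)$. Then $\ell(u_a)=\ell(z_a)-j_a$ is the number (5.3). At each vertex $i$, the lengths of the factors must add up to $\ell(w_i)=|\lambda_i|+\ell(\tau_i)$. So the $j_a$ satisfy (5.1), and the restriction holds automatically by Lemma 5.1. $\square$

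### 5.2 Proof of Theorem 3.5

The vector bundle $G\times^P(R/Z_{\mathbf f})$ on $G/P$ is generated by the sections coming from $R$, and $Y_\varphi$ is the zero scheme of the section $\varphi$. By generic smoothness, for general $\varphi$ this scheme is either empty or smooth of codimension $D$. Its class is the Euler class $\prod_aF_a$.

In $H^*(G/P)$, the symmetric polynomials of positive degree in each alphabet vanish. Apply Lemma 4.3 (i) to each $F_a$, with $N=e_{t(a)}$; for a loop, identify the two alphabets afterwards. Then take the coefficient of $\prod_i\mathfrak S_{w_i}(x^i)$, using (1.1). This gives the stated sum.

The class of a point is $\prod_i\mathfrak S_{\tau_i}(x^i)$, which gives the assertion about the number of points. All permutations in the sum lie in $S_L$ with $L=2\max_ie_i$. The witnesses described in the proof of Theorem 3.3 therefore show membership in #P. $\square$
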